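\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Exp{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\1{{\mathbf 1}}
\def\eps{\varepsilon}
\def\be{{\mathbf e}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\ud}{{\mathrm d}}
\newcommand{\ri}{{\mathrm i}}
\newcommand{\bd}{\bar\delta}

\title{A hull-avoiding random walk with positive speed\\ and no limiting direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar random walk $(X_n)$ that avoids the convex hull of its past, when its step lengths are independent copies of a positive random variable $R$. Angel, Benjamini and Vir\'ag asked whether some law for $R$ gives positive speed without convergence of direction. We show that one does. Whenever $\Exp R<\infty$, the ratio $\|X_n\|/n$ converges almost surely to a positive constant, and under a further logarithmic moment condition the direction converges too. But there are laws with $\Ex{}R<\infty$ for which $X_n/\|X_n\|$ is almost surely dense in the circle.

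The reason is that a long step of length $r$ at time $n$ sends the walk along a hyperbola, and so turns it through an angle of order $(r/n)^{1/2}$, much larger than $r/n$. To prove this we show that on large scales the walk bisects the angle of its hull. The main tool is a monotone comparison with walks started from the apex of a wedge.
\end{abstract}

\noindent{\em Keywords:} Self-interacting random walk; convex hull; rancher; heavy tails; law of large numbers; limiting direction; monotone coupling.

\noindent{\em AMS Subject Classifications:} 60K35 (Primary) 60F15; 60G50; 52A22 (Secondary)

\section{Introduction}
\label{sec:intro}

A simple way to make a random walk self-repelling is to let it react to one global feature of its previous trajectory. Comets, Menshikov, Volkov and Wade \cite{cmvw} took this feature to be the centre of mass. Angel, Benjamini and Vir\'ag \cite{abv} had earlier used the convex hull. For either model, the first questions are whether the walk has a speed and whether it has a limiting direction.

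The walk of \cite{abv}, known as the {\em rancher}, takes unit steps in the plane. Each direction is chosen uniformly from those that do not lead into the interior of the current hull. It was shown in \cite{abv} that $\limsup\|X_n\|/n>0$, and Zerner \cite{zern} proved that $\liminf\|X_n\|/n>0$. A limiting speed and direction were conjectured in \cite{abv}, and were established in \cite{cmw} for a version with finite memory. All this work concerns bounded steps. The last question in \cite{abv} is about unbounded ones:
\begin{quote}
``If longer step sizes are allowed what happens when the tail is thickened? Are there distributions which give positive speed without convergence of direction?''
\end{quote}
If the step length $R$ has infinite mean, then $\limsup\|X_n\|/n=\infty$ by the Borel--Cantelli lemma. So a finite speed requires $\Exp R<\infty$. In that case the $n$th step has length $o(n)$, and no late step can by itself turn a ballistic walk through a fixed angle. Nevertheless, the answer to the second question is yes.

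\begin{theo}
\label{main}
There is a law for $R$, with finite mean, such that almost surely $\|X_n\|/n$ converges to a constant in $(0,\infty)$, while every unit vector is a limit point of $X_n/\|X_n\|$.
\end{theo}

Our argument has a parallel in the treatment of the barycentric walk in \cite[Sections 5 and 6.2]{cmvw}. There the walk is viewed from its centre of mass, and a radial law of large numbers is obtained first. With that in hand, the increments of the direction are split into centred terms and a summable remainder, so that convergence is decided by a sum of squares. The heuristic below uses the same criterion. The difference is that our sum of squares can diverge.

Here is the informal reason. If a step of length $R_n$ at time $n$ turned the walk by $R_n/n$, then the squares would be summable whenever $\Exp R<\infty$. But a long step leaves a corner in the hull, which continues to push the walk sideways, and the eventual turn has order $(R_n/n)^{1/2}$. Suppose that steps of a large length $r$ have probability $\lambda/r$, so that they contribute $\lambda$ to the mean. The first of them arrives at time about $rE/\lambda$, with $E$ a unit exponential variable. The mean square of the resulting turn has order
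\begin{equation}
\label{entropy}
\Exp\min\{1,\lambda/E\}\asymp\lambda\log(1/\lambda).
\end{equation}
Along a sequence of widely separated lengths, these terms may have infinite sum even though the $\lambda$s are summable.

We know of no earlier result on the rancher with unbounded steps. The closest phenomenon that we know occurs for the kinetic prudent walk, which has a speed in the $L^1$ norm but no fixed direction \cite{bfv}; that is an effect of the square lattice. From \cite{abv,zern} we borrow the drift formula \eqref{drift}, the resulting submartingales, and the construction by rejection sampling. Our wedge walks play a role similar to that of the spatially homogeneous process in \cite{cmw}. The comparison in Section \ref{sec:comp} is modelled on the basic coupling of attractive particle systems \cite{lig}.

\section{The model and main results}

\subsection{Definitions and assumptions}

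Write $\be(\beta):=(\cos\beta,\sin\beta)$ and $\hat x:=x/\|x\|$. Let $\nu$ be the law of a random variable $R\in(0,\infty)$. Set $X_0:=0$, and let $K_n$ be the convex hull of $X_0,\ldots,X_n$. Given the past, $X_{n+1}-X_n$ is distributed as $R\be(\varphi)$. Here $\varphi$ is independent of $R$, and is uniform among the angles for which the ray from $X_n$ in direction $\be(\varphi)$ misses the interior of $K_n$. Our standing assumption is the following.
\begin{itemize}
\item[(A)] $\mu:=\Exp R<\infty$ and $\Pr[R\geq1]\geq1/2$.
\end{itemize}
The second condition only fixes the unit of length. Unless we say otherwise, $c$ and $C$ are positive constants that depend only on an upper bound for $\mu$, and they may change from line to line.

\subsection{Results}

Our first result is that a finite mean is enough for a speed.

\begin{theo}
\label{speed}
Suppose that (A) holds. There is a constant $v_\nu\in(0,\infty)$ such that $\|X_n\|/n\to v_\nu$ a.s.
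\end{theo}

Slightly more gives a direction as well. In particular, any moment of order greater than one suffices.

\begin{theo}
\label{dir}
There is an absolute constant $p$ such that, if (A) holds and $\Exp[R\log^p(1+R)]<\infty$, then $\hat X_n$ converges a.s.
\end{theo}

Our main result shows that the extra condition cannot be dropped. Together with Theorem \ref{speed}, it implies Theorem \ref{main}.

\begin{theo}
\label{nodir}
Let $\lambda_j\in(0,1)$ satisfy $\sum_j\lambda_j\leq1$ and $\sum_j\lambda_j\log(1/\lambda_j)=\infty$. There exist $1<r_1<r_2<\cdots$ and a law $\nu$ on $\{1,r_1,r_2,\ldots\}$, with $\nu(\{r_j\})\leq\lambda_j/r_j$ and hence $\mu\leq2$, such that a.s.\ every unit vector is a limit point of $\hat X_n$.
\end{theo}

For example, one may take $\lambda_j$ proportional to $j^{-1}\log^{-2}(j+1)$.

\subsection{Open problems and paper outline}

We have not optimized $p$, and our lengths $r_j$ are not explicit. In view of \eqref{entropy}, we conjecture that under (A) the direction converges if and only if $\sum_j\lambda_j\log(1/\lambda_j)<\infty$, where now $\lambda_j:=\Exp[R;\,2^j\leq R<2^{j+1}]$, $j\geq0$. Our comparison argument is planar, and says nothing about higher dimensions.

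Section \ref{sec:hyp} contains the geometry behind the square root. In Section \ref{sec:prop} we prove the comparison lemma and show that the walk escapes linearly. In Section \ref{sec:rec} we show that a direction which is normal to the hull at the walker soon becomes so again, and deduce an averaging principle. The theorems are proved in Section \ref{sec:proofs}.

\section{Motivation: the hyperbola}
\label{sec:hyp}

Suppose that a walker has travelled in a straight line from $0$ to $P=(\xi,0)$, where $\xi\geq1$. It then jumps to $x=P+\be(\varphi)$, where $\varphi\in[\pi/3,\pi/2]$. Afterwards its position $z$ moves away from the triangle $0Pz$ along the bisector of the angle at $z$. Then $\|z\|$ and $\|z-P\|$ grow at the same rate. So $z$ follows a hyperbola with foci $0$ and $P$, and
\begin{equation}
\label{hyp1}
Q:=\xi+\|z-P\|-\|z\|=\xi+1-\|x\|\in[1/4,1].
\end{equation}
The bounds hold because $\xi\leq\|x\|\leq(\xi^2+\xi+1)^{1/2}\leq\xi+3/4$. By the cosine rule,
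\begin{equation}
\label{hyp2}
\xi(1-\cos\arg z)=Q\Big(1-\frac{2\xi-Q}{2\|z\|}\Big)\in[1/8,1],\quad\text{when }\|z\|\geq2\xi.
\end{equation}
Thus the walker turns through an angle of order $\xi^{-1/2}$. The angle of the triangle at $z$ stays acute, so the radial speed is at least $2^{-1/2}$ times the speed. Most of our work goes into showing that the random walk really does follow the bisector.

\section{Properties of the walk}
\label{sec:prop}

\subsection{Proposals and normal arcs}

From now on we use a lazy version of the walk. Let $(R_n,\varphi_n)_{n\geq0}$ be i.i.d.\ {\em proposals}, where $R_n$ has law $\nu$ and $\varphi_n$ is an independent uniform angle. Proposal $n$ is accepted if $\be(\varphi_n)$ has positive scalar product with some outward normal to $K_n$ at $X_n$. The increment $\Delta_n:=X_{n+1}-X_n$ is then $R_n\be(\varphi_n)$, and otherwise it is $0$. Deleting the pauses recovers the original walk. Let $\F_n$ be the $\sigma$-algebra of the past at time $n$, and put $\ell_n:=\sum_{j<n}R_j$.

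We allow as an {\em initial state} any closed convex set $K_0$ and any point $X_0\in K_0$ at which the outward unit normals form a non-empty arc of length at most $\pi$. Then $K_n$ is the closed convex hull of $K_0$ and the path. The walk from the origin is in such a state from time $1$ onwards. Results for general initial states may thus be applied after any stopping time.

We write the normal arc at time $n$ as a real interval $N_n=[\beta_n^-,\beta_n^+]$. A proposal is accepted exactly when $\varphi_n$ has a representative in $(\beta_n^--\pi/2,\beta_n^++\pi/2)$. With this representative, we choose the interval $N_{n+1}$ so that
\begin{equation}
\label{arcs}
\emptyset\neq N_n\cap(\varphi_n-\pi/2,\varphi_n+\pi/2)\subseteq N_{n+1}\subseteq[\varphi_n-\pi/2,\varphi_n+\pi/2].
\end{equation}
In particular, consecutive arcs intersect. If $0\in K_n$, then $N_n$ lies within $\pi/2$ of $\arg X_n$.

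The {\em depth} in direction $\beta$ is $D_n(\beta):=\sup_{x\in K_n}(x-X_n)\cdot\be(\beta)$. It vanishes exactly on $N_n+2\pi\Z$, and obeys Lindley's recursion
\begin{equation}
\label{lindley}
D_{n+1}(\beta)=(D_n(\beta)-\Delta_n\cdot\be(\beta))^+.
\end{equation}
The {\em gain} $(\Delta_n\cdot\be(\beta)-D_n(\beta))^+$ is the increase of the support function of the hull in direction $\beta$. Integrating over the accepted angles gives
\begin{equation}
\label{drift}
\Exp[\Delta_n\mid\F_n,R_n]=\frac{R_n}{2\pi}\big(\be(\beta_n^-)+\be(\beta_n^+)\big).
\end{equation}
This vector is an outward normal. So for $z\in K_0$ the process $\|X_n-z\|$ is a submartingale, even given all the lengths.

To measure the effect of long steps, for $t\geq1$ let
\[
\delta(t):=t\,\Exp\min\{1,R^2/t^2\},\qquad\bd(t):=\Exp[R\min\{1,R/t\}].
\]
Then $1/(2t)\leq\delta(t)\leq\bd(t)\to0$ and $\sum_k\delta(2^k)<\infty$. Multiplying or dividing $t$ by $A\geq1$ changes either function by a factor of at most $A$.

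By a {\em noise term} we mean a process $M$ that is a martingale given the lengths, with $M_0=0$ and $|M_{n+1}-M_n|$ at most an absolute constant times $R_n$. Truncation at $t$, and the inequalities of Chebyshev and Doob, give for $t\in\N$ and $\eta\in(0,1]$
\begin{equation}
\label{noise}
\Pr[\ell_t\notin[t/4,2\mu t]]\leq C\delta(t),\qquad
\Pr\Big[\max_{n\leq t}|M_n|\geq\eta t\Big]\leq C\eta^{-2}\delta(t).
\end{equation}
The same truncation gives $\Exp(\ell_t-2\mu t)^+\leq Ct\bd(t)$. Hence, for any event $B$,
\begin{equation}
\label{ui}
\Exp[\ell_t;B]\leq Ct\big(\Pr[B]+\bd(t)\big).
\end{equation}

\subsection{Comparison with a wedge}
\label{sec:comp}

For $a\leq b\leq a+\pi$, the {\em wedge walk from $[a,b]$} starts at the apex of the convex cone whose normal arc is $[a,b]$. Its depths are initially zero on $[a,b]$ and infinite in all other directions, so its arcs stay in $[a,b]$. Its law is invariant under reflection in the axis of the wedge.

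\begin{lm}
\label{comp}
Let $X'$ be the wedge walk from $[a,b]$, and let $X$ be a walk with $\beta_0^-\leq a$, driven by the same proposals. Let $\eps\in[0,1]$. Suppose that $N_j\subseteq[b-\pi-\eps,b]$ for all $j\leq n$, and that no $\varphi_j$, $j<n$, is within $\eps$ of $b\pm\pi/2$ modulo $2\pi$. Then $\beta_n^-\leq\beta_n'^-$ and $\beta_n^+\leq\beta_n'^+$.
\end{lm}

\begin{proof}
For $\beta\in[a,b]$ let $H_j(\beta):=D_j(\beta)$ if $\beta\geq\beta_j^-$, and $H_j(\beta):=-D_j(\beta)$ otherwise. Thus $H_j$ is negative below $N_j$, zero on $N_j$, and positive above it. Define $H'_j$ likewise. Since $N'_j\subseteq[a,b]$ and $\beta_j^+\leq b$, the inequality $H_j\geq H'_j$ on $[a,b]$ implies $\beta_j^\pm\leq\beta_j'^\pm$. It holds for $j=0$, and we show that it is preserved.

Represent $\varphi=\varphi_j$ in $(b-3\pi/2+\eps,b+\pi/2-\eps)$. This is the representative in \eqref{arcs} for whichever walk accepts, and $|\varphi-\beta|<3\pi/2$ for $\beta\in[a,b]$. Put $u:=R_j|\cos(\varphi-\beta)|$. By \eqref{arcs} and \eqref{lindley}, an accepted step
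\begin{itemize}
\item[(i)] raises $H(\beta)$ by $u$ if $\beta\geq\varphi+\pi/2$;
\item[(ii)] lowers $H(\beta)$ by $u$ if $\beta\leq\varphi-\pi/2$;
\item[(iii)] otherwise moves $H(\beta)$ towards $0$ by $u$, stopping at $0$.
\end{itemize}
These maps are non-decreasing, so the order is preserved if the walks make the same decision.

If only $X'$ accepts, then $\varphi\geq\beta_j^++\pi/2\geq b-\pi/2-\eps$. By our assumption on $\varphi$, this forces $\varphi>b-\pi/2$, so (i) does not occur. Case (ii) preserves the order. In case (iii) we have $\beta>\beta_j^+$, whence $H'_{j+1}(\beta)\leq\max\{H'_j(\beta),0\}\leq H_j(\beta)$.

If only $X$ accepts, then $\varphi\leq\beta_j'^--\pi/2$, and so $\varphi<b-\pi/2$. Now (ii) does not occur, and (i) preserves the order. In case (iii) we have $\beta<\beta_j'^-$, whence $H_{j+1}(\beta)\geq\min\{H_j(\beta),0\}\geq H'_j(\beta)$.
\end{proof}

\subsection{Linear escape}

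\begin{lm}
\label{escape}
There are absolute constants $\eta_0,C>0$ with the following property. For any initial state and any interval $J$ of length $\pi+2\eta_0$, there is a noise term $M$ such that
\[
\ell_n\leq C\max_{j\leq n}\|X_j-X_0\|+M_n,\quad\text{whenever $N_j\subseteq J$ for all $j<n$.}
\]
\end{lm}

\begin{proof}
Centre $J$ at $0$, and write $x_n$ for the maximum. Write $\lesssim$ for an inequality that holds up to an absolute factor and an added noise term. Call $j$ {\em upper} if $\beta_j^->\pi/4$, {\em lower} if $\beta_j^+<-\pi/4$, and {\em central} otherwise. Split $\ell_n=\ell_n^++\ell_n^-+\ell_n^0$ accordingly.

At a central time, either $0\in N_j$, and the mean gain in direction $0$ is $R_j/\pi$, or an endpoint of $N_j$ lies in $[-\pi/4,\pi/4]$. So by \eqref{drift}, the sum of $\Delta_j\cdot\be(0)$ and this gain has conditional mean at least $(1/9-\eta_0)R_j$. At other times its mean is at least $-\eta_0R_j$. The total gain in any direction is at most $x_n$. Hence $\ell_n^0\lesssim x_n+\eta_0\ell_n$.

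At upper times, $\Delta_j\cdot\be(\pi/4)$ has mean at least $R_j/9$, if $\eta_0$ is small. Consider its sum over a maximal run of upper times starting at $u$. If $u=0$, the sum is at most $x_n$. If $u>0$, then $\pi/4\in N_{u-1}$, so $u-1$ is central and $D_u(\pi/4)\leq R_{u-1}$. By \eqref{lindley}, the sum is then at most $R_{u-1}$ plus the gain in direction $\pi/4$ during the run. Therefore $\ell_n^+\lesssim x_n+\ell_n^0$, and the same holds for $\ell_n^-$. We obtain $\ell_n\lesssim x_n+\eta_0\ell_n$, which suffices for small $\eta_0$.
\end{proof}

For the walk from the origin, let $S(d):=\min\{n:\|X_n\|\geq d\}$.

\begin{lm}
\label{double}
For $d\geq1$ we have $S(d)<\infty$ a.s. Given $\F_{S(d)}$, with probability at least $1-C\delta(d)$,
\begin{equation}
\label{good}
S(2d)\leq S(d)+Cd,\quad\text{and}\quad\|X_n\|\geq d/2\ \text{ for }S(d)\leq n\leq S(2d).
\end{equation}
Consequently $\liminf\|X_n\|/n\geq c$ a.s.
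\end{lm}

\begin{proof}
Proposals within $\pi/4$ of a fixed normal are accepted and leave it normal. A long enough run of them eventually occurs, so $S(d)<\infty$.

We may suppose that $d$ is large. Starting at $S(d)$, take $B$ consecutive blocks of $t:=\lfloor\eta_0d/(10\mu)\rfloor$ steps, where $B$ is a constant. By \eqref{noise}, we may assume that each block has total length in $[t/4,2\mu t]$, and that the finitely many noise terms used below are smaller than any prescribed multiple of $t$.

The submartingale $\|X_n\|$ then stays above $d/2$. So $\arg X_n$ changes by at most $\eta_0$ in each block. By Lemma \ref{escape}, during each block the walk reaches distance $ct$ from the block's starting point. This distance is also a submartingale, so it stays above $ct/2$ in the remaining blocks. The $B$ starting points are therefore $ct/2$-separated. If $B$ is large, one of them lies outside the disc of radius $2d$. This proves \eqref{good}. The last assertion follows from the Borel--Cantelli lemma with $d=2^k$.
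\end{proof}

\section{Recurrence of the normal directions}
\label{sec:rec}

\subsection{Waiting times}

\begin{df}
Let $a\leq b$. A time $n$ is an {\em $(a,b)$-visit} if $\beta_n^-\leq a$ or $\max_{j\leq n}\beta_j^+>b$.
\end{df}

The second alternative switches off our estimates once the arcs have passed $b$. Each result about visits has a mirror image, which we use without further comment. The next proposition is the main estimate of the paper.

\begin{proposition}
\label{wait}
There are absolute constants $\kappa,C$ for which the following holds. Fix the lengths, all in $(0,\rho]$ and with infinite sum. Let $a=b-\pi+s$, where $s\in(0,\pi]$, and suppose that $D_0\leq\rho$ on $[a,\beta_0^-)$. Then for all $t,y\geq0$,
\[
\Pr[\text{no $(a,b)$-visit $n$ has }\ell_n\in[t,t+y]]\leq\exp\{1-ys^\kappa/(C\rho)\}.
\]
\end{proposition}

\begin{proof}
Let $L_i:=C_1A^i\rho$. Here $C_1$ is large, $\eta\in(0,1/4]$ is small and $A\geq(1-\eta)^{-2}$ is large; they are absolute and are chosen in that order. We prove by induction on $i$ that the probability is at most $e^{1-y/L_i}$ whenever $s\geq\pi(1-\eta)^i$. This implies the proposition. For $i=0$ we have $a=b$, and every time is a visit.

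Let $s'\geq\pi(1-\eta)^{i+1}$, and suppose that the hypotheses hold for $a':=b-\pi+s'$. Put $s:=\min\{\pi,s'/(1-\eta)\}$, $a:=b-\pi+s$ and $L:=L_i$, so that $L\geq C_1\rho/s^2$. We drop $b$ from the name of a visit. Set $T_0:=0$. Let $U_k$ be the first $n$ with $\ell_n\geq\ell_{T_k}+L$, and let $T_{k+1}$ be the first $a$-visit at or after $U_k$. By the inductive hypothesis, $W_k:=(\ell_{T_{k+1}}-\ell_{T_k})/L$ satisfies
\begin{equation}
\label{cycle}
W_k\geq1,\qquad\Pr[W_k>1+x\mid\F_{T_k}]\leq e^{1-x}\quad(x\geq0).
\end{equation}
If $T_{k+1}$ is not an $a'$-visit, then $N_{T_{k+1}}$ meets $(a',a]$. Since $a-a'\leq\eta s$, in that case
\begin{equation}
\label{loss}
(X_{T_{k+1}}-X_u)\cdot\be(a')\geq-\eta s(\ell_{T_{k+1}}-\ell_u),\quad\text{for all }u\leq T_{k+1}.
\end{equation}

{\em Progress in one cycle.} For $k\geq1$, let $E_k$ be the event that either $[T_k,U_k]$ contains an $a'$-visit, or $(X_{U_k}-X_{T_k})\cdot\be(a')\geq c_0sL$. Let $E_0$ be the sure event. We claim that $\Pr[E_k\mid\F_{T_k}]\geq1/4$, for an absolute $c_0>0$ that does not depend on $\eta$.

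Start a wedge walk from $[a,b]$ at time $T_k$, with the same proposals. Let $z$ and $z'$ be the sums of the drifts \eqref{drift} of the two walks over $[T_k,U_k)$, and put $m:=(a+b)/2$. By symmetry, $z'\cdot\be(m+\pi/2)\leq0$ with probability at least $1/2$. Noise terms over this period have variance at most $C\rho L\leq Cs^2L^2/C_1$. So with probability at least $3/4$, the three noise terms used next are smaller than any prescribed multiple of $sL$.

Suppose that both events occur, and that there is no $a'$-visit in $[T_k,U_k]$. The arcs then lie in $(a',b]$, so the direction of $z$ lies in $[a',b]$. This interval is contained in $[m-\pi/2,m+\pi/2]$, on which $\sin(\beta-m)$ is increasing. Lemma \ref{comp} therefore gives
\[
z\cdot\be(m+\pi/2)\leq z'\cdot\be(m+\pi/2)\leq0.
\]
So the direction of $z$ lies in $[a',m]$, and
\[
z\cdot\be(a')\geq\|z\|\cos(m-a')=\|z\|\sin(s'-s/2)\geq s\|z\|/7.
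\]
By Lemma \ref{escape}, the submartingale $\|X_n-X_{T_k}\|$ reaches $cL$ by time $U_k$, so it is at least $cL/2$ at that time. Since $X_{U_k}-X_{T_k}-z$ is a noise term, $\|z\|\geq cL/4$, and the claim follows.

Put $\zeta_k:=2\eta W_k-c_0\1_{E_k}$. By the claim, \eqref{cycle} and the Cauchy--Schwarz inequality, $\Exp[e^{\zeta_k}\mid\F_{T_k}]\leq1$ if $\eta$ is small.

{\em A long wait is unlikely.} We may take $y\geq\rho$. Suppose that no $a'$-visit has $\ell_n\in[t,t+y]$. Let $u$ be the last $a'$-visit with $\ell_u<t$, or $0$ if there is none. In the first case $u+1$ is not an $a'$-visit, so $a'\in N_u$. In both cases $D_u(a')\leq\rho\leq c_0sL$. For $n>u$ with $\ell_n\leq t+y$ we have $D_n(a')>0$. So by \eqref{lindley}, $(X_n-X_u)\cdot\be(a')\leq c_0sL$ for these $n$.

Let $T_h\leq u<T_{h+1}$, and let $j\geq h$ be the last index with $\ell_{T_j}\leq t+y$. Taking $n=T_j$ and using \eqref{loss}, we find that
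\[
c_0\sum_{h<k<j}\1_{E_k}-\eta\sum_{h\leq k<j}W_k\leq c_0;
\]
this is trivial if $j=h$. Consequently
\[
\sum_{k=h}^j\zeta_k\geq\eta\sum_{k=h}^jW_k-3c_0\geq\eta(t+y-\ell_{T_h})/L-3c_0.
\]
For each $h$, apply the maximal inequality to the supermartingale $\exp\sum_{k=h}^j\zeta_k$, given $\F_{T_h}$. Then sum over $h$ with $\ell_{T_h}\leq t$. The numbers $\ell_{T_h}$ are $L$-separated, so our probability is at most $e^{3c_0}(1-e^{-\eta})^{-1}e^{-\eta y/L}$. It is also at most $1$, and hence at most $e^{1-y/(AL)}$ for large $A$.
\end{proof}

We now return to random lengths.

\begin{lm}
\label{wait2}
Let $0\leq b-a\leq\pi-s$, where $s>0$, and suppose that $D_0\leq d_0$ on $[a,\beta_0^-)$. For integers $t\geq0$ and $W\geq1$,
\[
\Pr[\text{no $(a,b)$-visit in }[t,t+W]]\leq Cs^{-2\kappa}\big((1+t/W)\delta(W)+d_0^2/W^2\big).
\]
\end{lm}

\begin{proof}
Condition on the lengths, and take $\rho:=\max\{d_0,R_0,\ldots,R_{t+W-1}\}$. Later lengths do not affect the event, and may be replaced by $\rho$. By \eqref{noise} we may assume that $\ell_{t+W}-\ell_t\geq W/4$. Proposition \ref{wait} then gives the bound $Cs^{-2\kappa}\min\{1,\rho^2/W^2\}$. Take expectations.
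\end{proof}

Call a sequence $(q_n)$ {\em negligible} if $\sum_k\max_{2^k\leq n<2^{k+1}}q_n<\infty$.

\begin{lm}
\label{density}
Let $s,\eta>0$. There are an integer $W_0$ and a negligible sequence $(q_n)$, depending on $\nu,s,\eta$, such that the following holds for any initial state and $0\leq b-a\leq\pi-s$. With probability at least $1-q_n$, at most $\eta n$ of the times $j\leq n$ after the first $(a,b)$-visit have no $(a,b)$-visit in $[j,j+W_0]$.
\end{lm}

\begin{proof}
Constants here depend on $\nu,s,\eta$. We may take $n$ and $W_0$ to be powers of two. A {\em wait} is the interval from one visit to the next. Let $W\geq4$ be a power of two, and let $i\geq0$. A wait of duration at least $W$ that starts in $[iW,(i+1)W)$ covers one of the eight equal parts of $[iW,(i+2)W]$. Apply Lemma \ref{wait2} at the first visit in $[iW,(i+1)W)$. It shows that such a wait has probability at most $C\delta(W)$, given $\F_{iW}$. In particular, we may discard waits of duration at least $n$.

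Let $\chi_{W,i}$ indicate that a wait of duration in $[W,2W)$ starts in $[iW,(i+1)W)$. The number of times in question is at most $2\sum W\chi_{W,i}$, summed over dyadic $W\in[W_0,n]$ and $i<n/W$. Put
\[
Y_{W,i}:=W\big(\chi_{W,i}-\Exp[\chi_{W,i}\mid\F_{iW}]\big).
\]
The subtracted terms total at most $Cn\sum_{W\geq W_0}\delta(W)$, which is at most $\eta n/4$ for large $W_0$.

Two of the $Y_{W,i}$ are orthogonal if their intervals $[iW,(i+3)W]$ are disjoint. Fix $(W,i)$, and consider the pairs $(W',i')$ with $W'\leq W$ whose intervals meet its interval. The sum of $|Y_{W',i'}|$ over these pairs is at most $CW$, since waits do not overlap and $\sum_{W'}\delta(W')<\infty$. So the variance of $\sum Y_{W,i}$ is at most $C\sum W\,\Exp|Y_{W,i}|\leq Cn\sum_{W\leq n}W\delta(W)$. By Chebyshev's inequality, the remaining probability is at most $Cn^{-1}\sum_{W\leq n}W\delta(W)$. This is summable over dyadic $n$.
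\end{proof}

\subsection{Averaging}

A {\em test function} is a function $g$ of an arc that is bounded by $1$ and is $1$-Lipschitz in each endpoint. For $w\in[0,\pi]$, let $\Pi_{w,L}$ be the law of the arc of the wedge walk from $[-w/2,w/2]$ at a uniform time in $\{0,\ldots,L-1\}$. It is invariant under $\beta\mapsto-\beta$.

For an interval $I=[a,b]$, let $E(I,s,n)$ be the event that
\begin{itemize}
\item $N_j\subseteq I$ for all $j<n$; and
\item each of $\beta_j^-\leq a+s$ and $\beta_j^+\geq b-s$ holds for some $j\leq sn$.
\end{itemize}

\begin{lm}
\label{sandwich}
Let $I$ have midpoint $m$ and length $w$, where $0\leq\eps\leq s<1$ and $s\leq w\leq\pi+\eps$. For any initial state and any test function $g$,
\[
\Big|\Exp\frac1L\sum_{j<L}g(N_j-m)-\Pi_{w-s,L}(g)\Big|\leq C\big(s+L\eps+\Pr[E(I,s,L)^{\rm c}]\big).
\]
\end{lm}

\begin{proof}
Write $I=[a,b]$. Start a wedge walk $X'$ from $[a+s,b]$ at the first time when $\beta_j^-\leq a+s$, or at $\lfloor sL\rfloor$ if that is sooner. Similarly start $X''$ from $[a,b-s]$. Use the same proposals for all three walks. By Lemma \ref{comp} and its mirror image, outside an event of probability $\Pr[E(I,s,L)^{\rm c}]+CL\eps$,
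\[
\beta_j''^\pm\leq\beta_j^\pm\leq\beta_j'^\pm,\quad\text{for }\lfloor sL\rfloor\leq j<L.
\]
When this holds, $|g(N_j-m)-g(N'_j-m)|$ is at most $\beta_j'^-+\beta_j'^+-\beta_j''^--\beta_j''^+$. This bounded variable has expectation exactly $2s$, by the symmetry of the two wedges. Finally, the delayed start of $X'$ and the displacement of its axis from $m$ each change the average by $O(s)$.
\end{proof}

\begin{proposition}
\label{average}
For $w\in[0,\pi]$, the laws $\Pi_{w,L}$ converge to a reflection-invariant law $\Pi_w$, and $|\Pi_w(g)-\Pi_{w'}(g)|\leq C|w-w'|$ for test functions $g$. Moreover, for each $s\in(0,1)$ there are $\eps>0$ and a negligible sequence $(q_n)$, depending on $\nu$ and $s$, such that
\begin{equation}
\label{aveq}
\Pr\Big[E(I,s,n),\ \Big|\frac1n\sum_{j<n}g(N_j-m)-\Pi_{w\wedge\pi}(g)\Big|>Cs\Big]\leq q_n
\end{equation}
for any initial state, any test function $g$, and any $I$ with midpoint $m$ and length $w\leq\pi+\eps$.
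\end{proposition}

\begin{proof}
For $w<s$ the bound \eqref{aveq} is trivial, so let $w\geq s$. Take $W_0$ from Lemma \ref{density} with parameters $s/2$ and $\eta=s^2$. Fix any $L\geq4W_0/s$, let $\eps:=s/L$, and split $[0,n)$ into blocks of $L$ steps.

A block with no $(a+s,b)$-visit in its first $sL$ steps contains at least $sL/2$ times $j$ with no visit in $[j,j+W_0]$. So on $E(I,s,n)$, apart from a negligible probability, the shifted event $E(I,s,L)$ fails in a proportion at most $Cs$ of the blocks.

For each block, take $\pm$ the difference between the block average of $g(N_j-m)$ and $\Pi_{w-s,L}(g)$. Subtract $2Cs$, and subtract a further $C$ if the shifted event fails. The result is bounded, and has non-positive conditional mean by Lemma \ref{sandwich}. Azuma's inequality now gives \eqref{aveq} with $\Pi_{w-s,L}$ in place of $\Pi_{w\wedge\pi}$.

For $w\leq\pi$, apply this to the wedge walk from $I$, for which $E(I,s,n)$ always holds. We get
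\[
\limsup_{n\to\infty}|\Pi_{w,n}(g)-\Pi_{w-s,L}(g)|\leq Cs,
\]
for all large $L$, uniformly in $w\in[s,\pi]$. Since $s$ is arbitrary, $\Pi_w$ exists. Letting $L\to\infty$ gives the Lipschitz bound. Finally, use the last display with $s/2$ in place of $s$. With the Lipschitz bound, it shows that $|\Pi_{w-s,L}(g)-\Pi_{w\wedge\pi}(g)|\leq Cs$ for large $L$ and all $w\in[s,\pi+\eps]$. This proves \eqref{aveq}.
\end{proof}

By symmetry and \eqref{drift}, the mean drift under $\Pi_w$ is $v(w)\be(0)$, where
\[
v(w):=\frac{\mu}{2\pi}\Pi_w(\cos\beta^-+\cos\beta^+).
\]

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{Straightness: Proof of Theorem \ref{dir}}

Consider the walk from the origin. Let $Q_n\geq0$ be the perimeter of $K_n$ minus $2\|X_n\|$. By Cauchy's formula, the increment of the perimeter is the integral of the gain over all directions. We have $|Q_{n+1}-Q_n|\leq4R_n$ and $Q_{S(d)}\leq2\pi d$. If $x\in K_n\setminus\{0\}$, comparison with the triangle $0xX_n$ gives $Q_n\geq\|x\|-x\cdot\hat X_n$, that is,
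\begin{equation}
\label{angle}
\|x\|\,\|\hat x-\hat X_n\|^2\leq2Q_n.
\end{equation}
Motion along the bisector does not increase $Q$. The next lemma is the random version of this fact.

\begin{lm}
\label{perim}
There is an absolute constant $\kappa_1$ such that, for integers $M\geq C$ and $W\geq1$, with $T:=M^3W$,
\[
\Exp[Q_{n+T}-Q_n\mid\F_n]\leq CT\big(M^{-1}+M^{\kappa_1}\bd(W)\big),\quad\text{on }\{\|X_n\|\geq MT\}.
\]
\end{lm}

\begin{proof}
Shift time so that $n=0$, rotate so that $\arg X_0=0$, and put $\eps:=1/M$. Split $[0,T]$ into $M^2$ {\em blocks} of $L:=MW$ steps, and split each block into {\em windows} of $W$ steps. Let $G$ be the event that:
\begin{itemize}
\item each window has total length at most $2\mu W$;
\item for all $a,b\in\eps\Z\cap[-4,4]$ with $0\leq b-a\leq\pi-\eps$, each window starting at or after the first $(a,b)$-visit contains an $(a,b)$-visit, and likewise for the mirror image.
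\end{itemize}
By \eqref{noise}, Lemma \ref{wait2} and a union bound, $\Pr[G^{\rm c}]\leq CM^{\kappa_1}\delta(W)$. On $G$, all arcs up to time $T$ lie in $J:=[-\pi/2-C\eps,\pi/2+C\eps]$.

Consider the block starting at time $u$, and let $x$ be its displacement. Write $\bigcup_{j\leq u}N_j=[A,B]$, with midpoint $m$ and length $w$. Let $G_u$ be the event that $G$ occurs and the arcs in this block lie in $[A-\eps,B+\eps]$. On $G\setminus G_u$ the range of the arcs grows by more than $\eps$. Hence
\begin{equation}
\label{stable}
\sum_u\Pr[G_u^{\rm c}]\leq CM+M^2\Pr[G^{\rm c}].
\end{equation}

On $G_u$, each window of the block contains a time with $\beta_j^-\leq A+C_2\eps$, for a suitable constant $C_2$. To see this, take grid points $a\in[A+(C_2-1)\eps,A+C_2\eps]$ and $b\in[B+\eps,B+2\eps]$. Then $b-a\leq\pi-\eps$ if $C_2$ is large, and the case $a>b$ is trivial. Similarly, each window contains a time with $\beta_j^+\geq B-C_2\eps$.

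So each $\beta\in[A+C_2\eps,B-C_2\eps]$ is normal at some time in the last window, and its final depth is at most $2\mu W$. Its gain over the block is therefore at most $x\cdot\be(\beta)+C\eps L$. There is no gain outside $[A-\eps,B+\eps]$. Let $\Gamma_u$ be the increase of the perimeter over the block, minus $2x\cdot\be(0)$. We have shown that on $G_u$,
\[
\Gamma_u\leq x\cdot f+C\eps L,\quad\text{where }f:=2\sin(w/2)\be(m)-2\be(0).
\]

The vector $f$ is $\F_u$-measurable. Suppose that $[A,B]\subseteq J$, as otherwise $G_u$ fails. Then $|m|\leq(\pi-w)/2+C\eps$, so $f\cdot\be(m)\leq C\eps$. If $w+2C_2\eps>\pi$, then $\|f\|\leq C\eps$. If not, apply Lemma \ref{sandwich} with $I=[A-C_2\eps,B+C_2\eps]$ and $s=2C_2\eps$, taking the $\eps$ of that lemma to be zero. By \eqref{drift} and symmetry, $\Exp[x\mid\F_u]$ is within $CL(\eps+\Pr[G_u^{\rm c}\mid\F_u])$ of a non-negative multiple of $\be(m)$. Using \eqref{ui} on $G_u^{\rm c}$, we get in all cases
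\[
\Exp[\Gamma_u\mid\F_u]\leq CL\big(\eps+\Pr[G_u^{\rm c}\mid\F_u]+\bd(L)\big).
\]
Finally $Q_T-Q_0\leq\sum_u\Gamma_u$, since $\|X_T\|-\|X_0\|\geq(X_T-X_0)\cdot\be(0)$. Now use \eqref{stable}.
\end{proof}

\begin{proposition}
\label{straight}
We have $Q_n/n\to0$ a.s. Moreover, there is an absolute constant $\gamma\in(0,1/4)$ such that, for $d\geq1$, we have $\Exp Q_{S(d)}\leq Cd\,\bd(d)^{2\gamma}$ and
\begin{equation}
\label{tail}
\Exp\Big[\sup_{n\geq S(d)}\|\hat X_n-\hat X_{S(d)}\|\ \Big|\ \F_{S(d)}\Big]
\leq C\big(Q_{S(d)}/d\big)^{1/2}+C\sum_{k\geq0}\bd(2^kd)^\gamma.
\end{equation}
\end{proposition}

\begin{proof}
Since $\|X_n\|\to\infty$, Lemma \ref{perim} applies to all but finitely many of the successive periods of $T$ steps. The increments of $Q$ over these periods are conditionally dominated in law by the integrable variable $4\ell_T$. So the martingale strong law applies, by the usual truncation. It gives $\limsup Q_n/n\leq C(M^{-1}+M^{\kappa_1}\bd(W))$ a.s. Let $W\to\infty$, and then $M\to\infty$.

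Put $2\gamma:=1/(\kappa_1+8)$. We claim that
\begin{equation}
\label{qstep}
\Exp[Q_{S(2d)}\mid\F_{S(d)}]\leq Q_{S(d)}+Cd\,\bd(d)^{2\gamma}.
\end{equation}
As $Q_{S(2d)}\leq4\pi d$, we may assume that $\bd(d)$ is small. Take $M:=\lfloor\bd(d)^{-2\gamma}\rfloor$ and $W:=\lfloor d/(2M^4)\rfloor\geq1$. Then $MT\leq d/2$ and $\bd(W)\leq4M^4\bd(d)$. So the bound in Lemma \ref{perim} is at most $CT\bd(d)^{2\gamma}$.

Let $\sigma$ be the first time in $S(d)+T\Z_+$ at which $\|X_\sigma\|<d/2$ or $\sigma\geq\min\{S(2d),S(d)+Cd\}$. By optional stopping, $Q_\sigma$ satisfies the bound in \eqref{qstep}. When \eqref{good} holds, $S(2d)\leq\sigma<S(2d)+T$. Hence the conditional mean of $Q_{S(2d)}$ exceeds that of $Q_\sigma$ by at most $4\mu T+Cd\,\delta(d)$. This proves \eqref{qstep}.

Iterating, and using $\bd(t/2)\leq2\bd(t)$, we find that
\[
\Exp[Q_{S(2^kd)}\mid\F_{S(d)}]\leq Q_{S(d)}+C2^kd\,\bd(2^kd)^{2\gamma}.
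\]
Starting from a radius in $[1,2)$ gives the bound on $\Exp Q_{S(d)}$. When \eqref{good} holds, \eqref{angle} gives $\|\hat X_n-\hat X_{S(2d)}\|^2\leq4Q_{S(2d)}/d$ for $S(d)\leq n\leq S(2d)$. Apply this at each radius $2^kd$, and use Jensen's inequality and Lemma \ref{double}. Summing over $k$ gives \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dir}.]
Take $p>1/\gamma$. The moment condition gives $\bd(t)\leq\mu t^{-1/2}+\Exp[R;R>t^{1/2}]=O(\log^{-p}t)$. So the expectation of the right-hand side of \eqref{tail} tends to $0$ as $d\to\infty$. Hence $\hat X_n$ is a.s.\ a Cauchy sequence.
\end{proof}

\subsection{The speed: Proof of Theorem \ref{speed}}

\begin{lm}
\label{ergodic}
For the walk from the origin, a.s., the empirical law of $N_j-\arg X_j$, $1\leq j\leq n$, converges to $\Pi_\pi$, and $\|X_n\|/n\to v(\pi)$. Also $v(w)\geq c$ for all $w\in[0,\pi]$.
\end{lm}

\begin{proof}
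Fix $s\in(0,1)$, and take $\eps$ from Proposition \ref{average}. Let $n_0:=\lfloor\eta n\rfloor$, where $\eta$ is a small multiple of $s^2$. Let $I$ be the interval of length $\pi+\eps$ centred at $m:=\arg X_{n_0}$. By \eqref{angle}, Lemma \ref{double} and the fact that $Q_n=o(n)$, we have $\arg X_j=m+o(1)$ uniformly for $j\in[n_0,n_0+n]$. So for large $n$ the arcs in this period lie in $I$.

At time $n_0+\lfloor sn\rfloor$, the component of $X$ in each of the directions $m\pm(\pi-s)/2$ is at least $cs^2n$. For large $n$ this exceeds $\ell_{n_0}$. So each of these directions is normal at some time in $[n_0,n_0+sn]$. Thus, a.s., the event $E(I,s,n)$ shifted to time $n_0$ occurs for all large $n$.

Apply \eqref{aveq} and the Borel--Cantelli lemma along $n=\lfloor(1+s)^i\rfloor$. It follows that all limit points of $n^{-1}\sum_{j=1}^ng(N_j-\arg X_j)$ are within $Cs$ of $\Pi_\pi(g)$. Letting $s\to0$ proves the first assertion.

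Next,
\[
0\leq\|X_{j+1}\|-\|X_j\|-\Delta_j\cdot\hat X_j\leq2R_j\min\{1,R_j/\|X_j\|\}.
\]
The averages of the right-hand side tend to $0$, since $\|X_j\|\to\infty$. So \eqref{drift} and the martingale strong law give $\|X_n\|/n\to v(\pi)$. Lemma \ref{double} shows that $v(\pi)\geq c$. The bound for all $w$ follows because $v$ is $C$-Lipschitz and $v(w)\geq(\mu/\pi)\cos(w/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{speed}.]
Proposal $j$ is accepted with conditional probability $(\pi+\beta_j^+-\beta_j^-)/(2\pi)$. By Lemma \ref{ergodic}, the proportion of accepted proposals converges a.s.\ to a constant in $[1/2,1]$. The speed of the original walk is $v(\pi)$ divided by this constant.
\end{proof}

\subsection{The effect of rare long steps}

In this subsection $\nu$ has bounded support in $[1,\infty)$ and $\mu\leq2$. Thus $c$ and $C$ are absolute.

Let $K$ be a compact convex set. Consider points $z\notin K$ for which the convex hull $K(z)$ of $K\cup\{z\}$ has non-empty interior. The normal arc $I(z)$ of $K(z)$ at $z$ has length $w(z)\in(0,\pi)$ and midpoint $m(z)$, both locally Lipschitz in $z$. The {\em bisector flow} is the solution of
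\begin{equation}
\label{flow}
\dot z=V(z):=v(w(z))\,\be(m(z)).
\end{equation}
The vector $V(z)$ has a positive component in every direction of $I(z)$. So $I(z)$, $K(z)$ and the distance from $z$ to $K$ all increase along the flow, which therefore exists for all time.

\begin{lm}
\label{fluid}
Let $z(t)$ solve \eqref{flow} with $z(0)=x$. Consider initial states such that $r^{-1}X_0\to x$, and $r^{-1}K_0\to K(x)$ in the Hausdorff metric, as $r\to\infty$. Then, in probability, $r^{-1}X_{\lfloor rt\rfloor}\to z(t)$ locally uniformly, and for each $t$ and each test function $g$,
\[
r^{-1}\sum_{j<rt}g\big(N_j-m(z(j/r))\big)\to\int_0^t\Pi_{w(z(u))}(g)\,\ud u.
\]
\end{lm}

\begin{proof}
Fix a time horizon and a compact neighbourhood of the orbit, within the domain of $V$. Implicit constants may depend on these and on $\nu$. Let $\tau>0$ be small. Suppose that at some time, which we call $0$, the rescaled state is within $o(1)$ of $(K(y),y)$, with $y$ in the neighbourhood.

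In the next $\tau r$ steps the rescaled walk moves by $O(\tau)$. Its hull contains $K$ up to an error $o(1)$. So its arcs stay in an interval $I$ obtained by enlarging $I(y)$ by $O(\tau)$ at each end, and $I$ has length less than $\pi$. The initial depths on $I(y)$ are $o(r)$. By Lemma \ref{wait2}, with probability tending to one, the arcs reach each end of $I(y)$ in any prescribed part of this period whose duration is of order $r$.

We may therefore apply Proposition \ref{average}, with $s=O(\tau)$, between times $t'r$ and $t''r$, for any $0\leq t'<t''\leq\tau$. With probability tending to one, the average of $g(N_j-m(y))$ over this interval is $\Pi_{w(y)}(g)+O(\tau)$. By \eqref{drift} and \eqref{noise}, the rescaled displacement is
\begin{equation}
\label{euler}
(t''-t')\big(V(y)+O(\tau)\big)+o(1).
\end{equation}
This holds uniformly in $t'$ and $t''$, because the steps are bounded.

For small $\tau$, the main term in \eqref{euler} has a positive component in every direction of $I$. There is no gain in other directions. Comparing support functions, we see that the rescaled hull at time $\tau r$ is within $o(1)$ of $K(y')$, where $y'$ is the rescaled position. So the argument can be repeated from $y'$.

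We have obtained an Euler scheme for \eqref{flow} with local error $O(\tau^2)+o(1)$. Since $V$ is locally Lipschitz, its global error is $O(\tau)+o(1)$. Let $r\to\infty$, and then $\tau\to0$.
\end{proof}

Fix $\lambda\in(0,1)$. Let $X$ be the walk from the origin with law $\nu$. Let $X^r$ be the walk whose proposals have length $r$ with probability $\lambda/r$, and otherwise have law $\nu$. We couple them as follows. Until it first accepts a long proposal, $X^r$ uses the proposals of $X$ in order, with independent long proposals inserted among them. Afterwards it uses fresh proposals. By Theorem \ref{dir}, $X$ and $X^r$ have limiting directions, say $\be(\alpha)$ and $\be(\alpha^r)$.

\begin{proposition}
\label{kick}
There is a symmetric random angle $\Theta$, whose law depends on $\nu$ and $\lambda$, such that for each $k\in\N$,
\begin{equation}
\label{indep}
\Exp[e^{\ri k(\alpha^r-\alpha)}\mid X]\to\Exp\cos k\Theta\quad\text{in $L^1$, as }r\to\infty.
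\end{equation}
Moreover, there are constants $c>0$ and $\lambda_0(k)>0$, not depending on $\nu$, such that
\begin{equation}
\label{spread}
|\Exp\cos k\Theta|\leq1-c\lambda\log(1/\lambda),\quad\text{for }\lambda\leq\lambda_0(k).
\end{equation}
\end{proposition}

\begin{proof}
{\em The scaling limit.} Define a process $Z$ as follows. It starts at $0$ with velocity $v(\pi)\be(0)$. Unit jumps in uniform directions are proposed at rate $\lambda$. Suppose that the normal arc of the hull of $Z$, at its current position, has length $w$ and midpoint $m$. A proposal is then accepted if it is within $\pi/2$ of $m+N$, where $N$ is an independent sample from $\Pi_w$. After an accepted jump, $Z$ follows \eqref{flow}, with $K$ the hull just before the jump. The law of $Z$ is invariant under reflection in the first axis.

Rotate $r^{-1}X^r_{\lfloor rt\rfloor}$ through $-\alpha$. We claim that, a.s., its conditional law given $X$ converges to that of $Z$. Between accepted long proposals, $X^r$ is a walk with law $\nu$, interrupted at the points of an independent Bernoulli process. Its rescaled path, and the empirical measure of its times and arcs, converge by Lemma \ref{ergodic} in the first phase and by Lemma \ref{fluid} in later phases. Hence the rescaled times of the long proposals, marked with the centred arcs that they meet, converge to a Poisson process of intensity $\lambda\,\ud t\,\Pi_w$. An accepted jump leaves the hull, and a.s.\ creates a hull with interior, so Lemma \ref{fluid} applies to the next phase. The claim follows by induction on the number of accepted jumps.

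Let $\Theta_d$ be the argument of $Z$ when $\|Z\|$ first reaches $[d,\infty)$. This time is finite, since $v\geq c$ and there are arbitrarily long periods without proposals, in each of which the velocity turns by less than $\pi/2$. For $d$ outside a countable set, which we avoid, the conditional law of $\arg X^r_{S(dr)}-\alpha$ converges to that of $\Theta_d$.

For large $r$, the step law of $X^r$ has mean at most $3$ and satisfies $\bd(t)\leq3r/t$. So Proposition \ref{straight} gives, uniformly in $r$,
\[
\Exp\sup_{n\geq S(dr)}\|\hat X^r_n-\hat X^r_{S(dr)}\|\leq Cd^{-\gamma}.
\]
It follows that $\be(\Theta_d)$ converges in $L^1$ to some $\be(\Theta)$, and that \eqref{indep} holds.

{\em The size of the turn.} Let $\lambda$ be small, and take $d\in[1/\lambda,2/\lambda]$. For $1\leq2^i\leq\lambda^{-\gamma}$, let $A_i$ be the event that:
\begin{itemize}
\item the first proposal to $Z$ comes at a distance $\xi\in[2^i,2^{i+1})$ from $0$;
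\item it has angle in $[\pi/3,\pi/2)$, and is accepted;
\item there is no other proposal before $\|Z\|$ reaches $d$.
\end{itemize}
The first condition has probability at least $c\lambda2^i$. An angle in $[\pi/3,\pi/2)$ is accepted whenever $\beta^+\geq0$, which has $\Pi_\pi$-probability at least $1/2$. The process then follows the hyperbola of Section \ref{sec:hyp}, and reaches radius $d$ within time $Cd$. Hence $\Pr[A_i]\geq c\lambda2^i$. On $A_i$, by \eqref{hyp2},
\[
c2^{-i/2}\leq|\Theta_d|\leq C2^{-i/2}.
\]

The event corresponding to $A_i$ for $X^r$ belongs to $\F_{S(dr)}$. On it, \eqref{hyp1} shows that $Q_{S(dr)}\leq2r$ with probability tending to one. Apply \eqref{tail}, and pass to the limit, to get
\[
\Exp\big[\|\be(\Theta)-\be(\Theta_d)\|\bigm|A_i\big]\leq C\lambda^\gamma.
\]
This is much smaller than $2^{-i/2}$, which is at least $\lambda^{\gamma/2}$. So, given $A_i$, with probability at least $1/2$ the angle $|\Theta|$ also lies between two absolute multiples of $2^{-i/2}$. In that case $1-|\cos k\Theta|\geq c2^{-i}$, provided that $i\geq i_0(k)$. The events $A_i$ are disjoint, and so
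\[
1-|\Exp\cos k\Theta|\geq c\sum_{i\geq i_0(k)}2^{-i}\Pr[A_i]\geq c\lambda\big(\gamma\log_2(1/\lambda)-i_0(k)\big).
\]
This gives \eqref{spread}.
\end{proof}

\subsection{No limiting direction: Proof of Theorem \ref{nodir}}

\begin{proof}[Proof of Theorem \ref{nodir}.]
We construct walks $X^{(j)}$ with bounded step laws $\nu_j$ and limiting directions $\be(\alpha_j)$. Let $\nu_0$ be the unit mass at $1$, and let $n_0:=1$. Write $\G_j:=\sigma(X^{(0)},\ldots,X^{(j)})$.

Given $X^{(j-1)}$, let $X^{(j)}$ be the coupled walk of Proposition \ref{kick}, with $\nu=\nu_{j-1}$, $\lambda=\lambda_j$ and $r=r_j$. We take its additional randomness to be independent of $\G_{j-1}$. Each $\nu_j$ has mean at most $1+\sum_i\lambda_i\leq2$, so the proposition applies at every stage. Let $\Theta_j$ now denote the angle that it provides. Choose $r_j$ larger than all previous lengths, and so large that $n_{j-1}\lambda_j/r_j\leq2^{-j}$ and
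\begin{equation}
\label{stage}
\Exp\big|\Exp[e^{\ri k(\alpha_j-\alpha_{j-1})}\mid\G_{j-1}]-\Exp\cos k\Theta_j\big|\leq2^{-j},\quad\text{for }1\leq k\leq j.
\end{equation}
Then choose $n_j>n_{j-1}$ such that $\Exp\|\hat X^{(j)}_{n_j}-\be(\alpha_j)\|\leq2^{-j}$.

The walks $X^{(j-1)}$ and $X^{(j)}$ agree up to time $n_{j-1}$ with probability at least $1-2^{-j}$. By the Borel--Cantelli lemma, there is a process $X$ that a.s.\ agrees with $X^{(j)}$ up to time $n_j$, for all large $j$. The laws $\nu_j$ converge in total variation to a law $\nu$ of the stated form, and $X$ is the walk with step law $\nu$. Moreover, $\hat X_{n_j}-\be(\alpha_j)\to0$ a.s. It remains to show that the sequence $\be(\alpha_j)$ is dense.

Fix $k\in\N$ and $m\geq0$. For $j>h\geq\max\{k,m\}$, repeated use of \eqref{stage} gives
\[
\Exp\big|\Exp[e^{\ri k\alpha_j}\mid\G_m]\big|\leq\prod_{i=h+1}^j|\Exp\cos k\Theta_i|+2^{-h}.
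\]
By \eqref{spread} and the divergence of $\sum_i\lambda_i\log(1/\lambda_i)$, the product tends to $0$ as $j\to\infty$. Since $h$ is arbitrary, the left-hand side tends to $0$. Thus the conditional law of $\alpha_j$ given $\G_m$ converges in probability to the uniform law on the circle.

Let $B$ be the event that $\alpha_j$ lies in a given arc of length $y>0$ for infinitely many $j$. We have shown that $\Pr[B\mid\G_m]\geq y/(2\pi)$ a.s., for every $m$. L\'evy's zero--one law gives $\Pr[B]=1$. Taking all arcs with rational endpoints, we see that a.s.\ every unit vector is a limit point of $\hat X_n$. Deleting the pauses does not change the set of limit points.
\end{proof}

\end{document}
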